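\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{defn}{Definition}
\newcommand{\T}{\mathbb{T}} \newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\eps}{\varepsilon}
\newcommand{\jj}{\mathbf{j}} \newcommand{\cc}{\mathbf{c}}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Realizations of Rotations on Surfaces]{Smooth Realizations of
  All Irrational Rotations on All Closed Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Every closed connected surface carries an area preserving $C^\infty$
  diffeomorphism isomorphic to any given irrational rotation of the
  circle, and more generally to any aperiodic ergodic automorphism with
  pure point spectrum. Neither an arithmetic condition nor a circle
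  action is needed. The diffeomorphisms have zero topological entropy,
  and we determine which compact orientable surfaces with boundary
  carry such a realization of a rotation.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{smooth realization} of an automorphism of a Lebesgue space is
an isomorphic copy of it which is a $C^\infty$ diffeomorphism of a
compact manifold preserving a smooth volume. Not every automorphism has
one: an example of zero entropy is given in \cite{OAI}. When a
realization exists, one may ask which manifolds can carry it. The basic
test case is an irrational rotation, whose realizations on manifolds
other than the circle are called non-standard.

Anosov and Katok \cite{AK} found non-standard realizations of some
Liouville rotations. Fayad, Saprykina and Windsor \cite{FSW} realized
every Liouville rotation on every compact connected manifold of
dimension at least two with an effective volume preserving circle
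action. They left the Diophantine case open; see also \cite{FK}.
Banerjee \cite{Ba} gave real-analytic realizations of some rotations on
the torus, and Benhenda \cite{Be} showed that the realized angle can be
rationally independent of the angle of the pseudo-rotation that
realizes it.

We remove both hypotheses of \cite{FSW} for closed surfaces. Dimension
two is where a circle action is most restrictive, since it forces the
Euler characteristic to be nonnegative. We know of no earlier
realization of any irrational rotation on a closed surface of negative
Euler characteristic.

\begin{defn}
  A compact connected surface \emph{has a handle} if it is the
  connected sum of a torus and another compact surface.
\end{defn}

Every closed surface has a handle or has nonnegative Euler
characteristic. We write $\T=\R/\Z$, use $\lambda$ for Lebesgue
measure, and put $R_t(x,y)=(x+t,y)$ on $\T\times[0,1]$ and on $\T^2$.

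\begin{thm}\label{thm:main}
  Let $M$ be a compact connected surface, possibly non-orientable or
  with boundary, and let $\mu$ be a smooth positive probability density
  on $M$. Suppose that $M$ has a handle or has nonnegative Euler
  characteristic. Then every aperiodic ergodic automorphism with pure
  point spectrum, in particular every irrational rotation, is
  isomorphic to some $T\in\diff^\infty(M,\mu)$ of zero topological
  entropy.
\end{thm}

This follows from a more precise result on two model surfaces.

\begin{thm}\label{thm:model}
  Every aperiodic ergodic automorphism with pure point spectrum is
  isomorphic to
  \begin{enumerate}
  \item some $T\in\diff^\infty(\T^2,\lambda)$ which agrees with the
    identity to infinite order along a straight segment;
  \item some $T\in\diff^\infty(\T\times[0,1],\lambda)$ which agrees
    with a rotation $R_t$ to infinite order along the boundary.
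  \end{enumerate}
  In both cases $T$ is a $C^\infty$ limit of periodic diffeomorphisms.
\end{thm}

For orientable surfaces the hypothesis of Theorem \ref{thm:main} is
sharp.

\begin{cor}\label{cor:sharp}
  A compact connected orientable surface carries a smooth realization
  of a given irrational rotation with zero topological entropy if and
  only if it is not a sphere with three or more holes.
\end{cor}

The proof is by approximation by conjugation \cite{AK} and borrows
several other ideas. We use conjugacies that change by one factor at a
time along a tower, and so can be far more distorted than the
perturbations producing them. This device is central to the mixing
pseudo-rotations of Wang, Yu and Zhou \cite{WYZ}. Magnifying small
perturbations by passage near a saddle is familiar from \cite{GTS}, and
building return maps from commutators from \cite{BGH}. Permuting
rectangles by shears appears in \cite{BK}, computing with the baker's
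map in \cite{Moore}, and transplanting a flat map to another surface in
\cite{K79}. The step that reaches higher genus is
Lemma~\ref{lem:slow}. It slows a periodic map of the torus almost to a
halt near a segment while keeping it periodic.

We do not treat higher dimensions. If positive topological entropy is
allowed, the case of a sphere with at least three holes remains open.
So do those of a projective plane with at least two holes and a Klein
bottle with at least one.

\section{Construction}

\subsection{Outline}

By the Halmos--von Neumann theorem we must realize a translation
$\theta\mapsto\theta+\alpha$ with dense orbits on an infinite compact
metrizable abelian group $X$, with Haar measure $m$. We treat the torus
and the annulus together. The map $T$ will be the limit of
\[
  T_n=H_nR_{\rho_n}H_n^{-1},\qquad H_n=E_nG_n,
\]
where the rationals $\rho_n$ do not depend on $(X,\alpha)$.

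The map $G_n$ acts separately on the levels of a tower for
$R_{\rho_n}$. It is much more distorted than $E_n$, but our
perturbations need to be small only in comparison with $E_n$. On some
levels $G_n$ is strongly hyperbolic. There it turns small perturbations
into maps of order one on the levels of the next tower, and from these
we assemble $G_{n+1}$. On a few levels $G_{n+1}$ is again hyperbolic. On
most levels it imitates addition in $X$, which makes a sequence of
approximate factor maps to $X$ converge.

\subsection{Reduction}

We deduce Theorem \ref{thm:main} from Theorem \ref{thm:model}. By
Moser's theorem, in the form given in \cite{BMPR}, any two smooth
positive probability densities on $M$ differ by a diffeomorphism. So it
suffices to treat one density on each surface.

Let $M=\T^2\#M'$. Present $M'$ as a polygon with an even number of
sides, some of which are identified in pairs. Cut the flat torus along
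the segment of Theorem \ref{thm:model}(1). Starting at an endpoint,
divide the resulting boundary circle into the same number of equal
arcs, and identify these isometrically in the same pattern. We obtain
$M$ with a metric that is flat away from finitely many vertices. At a
vertex of total angle $\gamma$ use the polar chart
\[
  (r,\phi)\mapsto\bigl(r\sqrt{\gamma/\gamma_0},\,
  \phi\gamma_0/\gamma\bigr),
\]
with $\gamma_0=2\pi$ at interior vertices and $\gamma_0=\pi$ at boundary
vertices. These charts preserve area, so $M$ acquires a smooth structure
and a smooth density. The derivatives of the charts and their inverses
grow at most like a negative power of the distance to the segment. All
derivatives of $T^{\pm1}-\id$ decay faster than any power of this
distance. Hence $T$ extends by the identity to a diffeomorphism of $M$.

The remaining surfaces are obtained from the annulus by treating each
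boundary circle in one of three ways: keeping it, identifying $x$ with
$x+\frac12$ on it, or collapsing it by the chart $\sqrt y\,e^{2\pi ix}$.
Rotations descend smoothly, and by the same argument so does the map of
Theorem \ref{thm:model}(2).

A limit of periodic maps has no hyperbolic periodic point, so it has
zero topological entropy by \cite{K80}. The variational principle
carries this over to $M$.

For Corollary \ref{cor:sharp} it remains to exclude a sphere with three
or more holes. All powers of a realization of an irrational rotation are
ergodic. Take a power which preserves the orientation and each boundary
circle, and collapse these circles. This gives a transitive orientation
preserving homeomorphism of $S^2$ with three fixed points. By
\cite[Corollary J]{LT}, such a map has a topological horseshoe, hence
positive entropy.

\subsection{Notation and Inductive Hypotheses}

Put $\eps_n=2^{-n-10}$ and $\rho_0=p_0/q_0=1/2^{20}$. Let $K_0$ be a
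large power of $2$, and put
\[
  K_{n+1}=2^{\lceil K_n^{1/4}\rceil},\quad
  N_n=2^{\lceil K_n^{1/2}\rceil},\quad
  \Lambda_n=2^{K_n}N_n^{-6},\quad \eta_n=K_n^{-3}.
\]
Choose $\rho_n=p_n/q_n$ with
\[
  p_{n+1}q_n-p_nq_{n+1}=1,\qquad
  1+10\eps_n\le \frac{q_{n+1}}{2^{K_n}q_n}\le1+11\eps_n .
\]
The letter $C$ denotes absolute constants, and $C_r$ constants depending
only on $r$. We have $1/\eps_n\le\log K_n$ and
$\log q_n\le C\log^4K_n$. Consequently all comparisons of size below
hold for every $n$ once $K_0$ is large. In passing from $n$ to $n+1$ we
drop the index $n$ and replace $n+1$ by a prime. We put
$\beta=\rho'-\rho=1/(qq')$. \emph{Most} means all outside a set of
relative measure $C\eps_n$.

Let $\|f\|_r$ be the $C^r$ norm, including that of $f^{-1}$ if $f$ is a
diffeomorphism. A map or vector field used at step $n$ is \emph{tame} if
its $C^r$ norm is at most $\exp(C_rK^{2/3})$ for every $r$. A map is
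\emph{tiny} if it is within $2^{-K}\exp(C_rK^{2/3})$ of the identity in
every $C^r$. The chain rule and Gronwall's inequality give two bounds:
\begin{equation}\label{eq:bounds}
  \|f_1\cdots f_k\|_r\le\bigl(C_r\max_i\|f_i\|_r\bigr)^{rk},\qquad
  \log\|f\|_r\le C_r\Bigl(1+\int_0^1\|\mathcal X_t\|_r\,dt\Bigr),
\end{equation}
where in the second $f$ is the time-one map of the field $\mathcal X_t$.
All diffeomorphisms below preserve area.

Let $w_n=2^{K_n}/q_{n+1}$ and define $s_n\ge5\eps_n$ by
$(1+2s_n)w_n=1/q_n$. The \emph{levels} of stage $n$ are the images of
the charts
\[
  \kappa_j(s,y)=\bigl(\rho(j+y)+ws,\;y\bigr),\qquad
  s\in[-s_n,1+s_n],\quad y\in[0,1],\quad j\in\Z/q\Z .
\]
They tile the surface, and $R_\rho\kappa_j=\kappa_{j+1}$. The
\emph{gap} is the set where $s\notin[-3\eps,1+3\eps]$. The \emph{cut} is
the set where $s=-s_n$. On the torus $R_\rho$ is the time-one map of the
constant field $(\rho,1)$, and the cut is one of its closed orbits. In
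the charts we use
\begin{gather*}
  I_n=[4\eps,1-4\eps],\qquad V_n=[0,1]\times I_n,\\
  W_n=[-\eps,1+\eps]\times[3\eps,1-3\eps],\qquad
  o_n=(-\eps/2,1/2).
\end{gather*}
Let $(u,v)$ be coordinates centered at $o_n$, and let
$B_n=\{|u|,|v|\le\eta\}$.

\begin{defn}
  An \emph{amplifier} of stage $n$ is a diffeomorphism supported in
  $W_n$ which maps a point $(u,v)\in B_n$ into $B_n$ exactly when
  $|u|\le\eta/\Lambda$, and then sends it to $(\Lambda u,v/\Lambda)$.
\end{defn}

An \emph{$n$-cell} is a dyadic subinterval of $I_n$ of length
$K_n^{-100(n+1)}$. We shall choose increasing sets $\Omega_n$ of at most
$2n$ characters $X\to\T$ which exhaust the dual group. Let $|\theta|_n$
be the largest distance from $\chi(\theta)$ to $0$ for
$\chi\in\Omega_n$. An $X$-valued function is \emph{$n$-uniform} if its
distribution can be coupled with $m$ so that the mean distance for
$|\cdot|_n$ is at most $K_n^{-6}$.

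Stage $n$ consists of a diffeomorphism $E_n$, diffeomorphisms $g_j$
($0\le j<q$) supported in the interior of $W_n$, a function
$\Theta_n:I_n\to X$ constant on $n$-cells, and permutations $\sigma_i$
($0\le i<2^K$) of the $n$-cells, acting by translations. We let $G_n$ be
$\kappa_jg_j\kappa_j^{-1}$ on level $j$, and require the following.
\begin{enumerate}
\item[(A)] $g_0=\id$, and there are $0<j_1<\dots<j_{200}\le3\eps q$ at
  which $g_j$ is alternately the identity and one fixed amplifier.
\item[(B)] $g_j(s,y)=(s,\sigma_{\lfloor2^Ks\rfloor}y)$ for most
  $(j,s,y)$ with $(s,y)\in V_n$.
\item[(C)] $\Theta_n$ is $n$-uniform, and for each $i$ the mean of
  $|\Theta_n\circ\sigma_i-\Theta_n-iq\alpha|_n$ is at most $2K^{-5}$.
\item[(D)] On the annulus, $E_n$ is the identity near the boundary. On
  the torus, there are a rectangle
  $\Pi_n=[-\xi_n,\xi_n]\times[-\zeta_n,\zeta_n]$, with coordinates
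  $(\xi,\zeta)$, and area preserving affine embeddings
  $\iota_n,A_n:\Pi_n\to\T^2$ with $E_n\iota_n=A_n$. The map $\iota_n$
  sends a constant field $\nu_n\partial_\xi$ to $(\rho,1)$ and the axis
  $\zeta=0$ into the cut. Moreover
  \[
    \|D\iota_n\|\le q^2,\quad \nu_n\ge1/q,\quad 1/K\le\zeta_n\le1,\quad
    \nu_n\zeta_n\le\eps/q,\quad \xi_n=\tfrac14-\sum_{k<n}K_k^{-1}.
  \]
\end{enumerate}
The bound on $\nu_n\zeta_n$ puts $\iota_n\Pi_n$ inside the gap.

To start, take $E_0=\id$, $\Omega_0=\varnothing$, $\Theta_0=0$ and
$\sigma_i=\id$. Let $g_2,g_4,\dots,g_{200}$ be an amplifier, constructed
as in Lemma \ref{lem:words}, and let the other $g_j$ be the identity.
Take $\nu_0=1/q_0$ and $\zeta_0=\eps_0$, and let $\iota_0=A_0$
parametrize a flow box along the cut. We now construct stage $n+1$ from
stage $n$.

\subsection{Approximate Factor Maps}

Define an $X$-valued map by
\begin{equation}\label{eq:pi}
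  \pi_n\bigl(H_n\kappa_j(s,y)\bigr)
  =\Theta_n(y)+\bigl(j+q\lfloor2^Ks\rfloor\bigr)\alpha,
  \qquad 0\le j<q,\ (s,y)\in V_n,
\end{equation}
and $\pi_n=0$ elsewhere. Then $\pi_nT_n=\pi_n+\alpha$ at most points.
The next lemma changes $\Theta_n$ slightly, so that its values also
record a position. Let $\mathcal C$ be the set of dyadic subintervals of
$I_{n+1}$ of length $1/K'$.

\begin{lem}\label{lem:labels}
  There are $\Omega_{n+1}$, an $(n+1)$-uniform function $\Theta_{n+1}$
  constant on $(n+1)$-cells, and Borel maps
  $\jj_n:X\to\{0,\dots,q-1\}$ and $\cc_n:X\to\mathcal C$ with the
  following properties. Put $j(y)=\jj_n(\Theta_{n+1}(y))$. For most
  $y\in I_{n+1}$,
  \begin{enumerate}
  \item $y\in I_n$ and
    $|\Theta_{n+1}(y)-j(y)\alpha-\Theta_n(y)|_n\le K^{-4}$;
  \item if $|\theta-\Theta_{n+1}(y)|_{n+1}\le K'^{-3}/2$, then
    $y\in\cc_n(\theta)$ and $\jj_n(\theta+t\alpha)\equiv j(y)+t \pmod q$
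    for $0\le t<q'$.
  \end{enumerate}
\end{lem}

\begin{proof}
  A grid of mesh $\gamma$ in $\T^{\Omega_n}$ cuts $X$ into at most
  $(2/\gamma)^{2n}$ atoms. Comparing masses atom by atom, we see that
  the empirical distribution of $k$ independent points can be coupled
  with the average of their laws at expected mean distance at most
  \begin{equation}\label{eq:sample}
    \gamma+\bigl((2/\gamma)^{2n}/k\bigr)^{1/2}.
  \end{equation}
  More than $\sqrt{K'}$ intervals of $\mathcal C$ lie outside $I_n$. So
  $\Theta_n$ extends to an $n$-uniform function on $\mathcal C$. Fix a
  corresponding coupling of a uniform $c\in\mathcal C$ with a Haar
  distributed $\theta_0\in X$.

  Take $\gamma=K^{-6}$. For each atom, cut $[0,1)$ into intervals
  indexed by $c\in\mathcal C$, whose lengths are the conditional
  probabilities of $c$ given that $\theta_0$ lies in the atom. For
  $(\theta,z)\in X\times[0,1)$ put $\jj=\lfloor qz\rfloor$. Let $\cc$ be
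  the index of the interval containing $qz-\jj$, in the subdivision that
  belongs to the atom of $\theta-\jj\alpha$. Under $m\times\lambda$ the
  point $\theta-\jj\alpha$ is Haar distributed and independent of
  $qz-\jj$. Hence $\cc$ is uniform, and the mean of
  $|\theta-\jj\alpha-\Theta_n(\cc)|_n$ is at most $2K^{-6}$.

  Call $(\theta,z)$ stable if $\jj$ and $\cc$ do not change when $\theta$
  and $z$ move by at most $K'^{-3}$. By averaging over translates of the
  grid, we may assume that $\jj$ and $\cc$ are almost everywhere
  continuous, and that the unstable points lie in a set with null
  boundary and measure at most $C(nK^6+qK')K'^{-3}\le1/K'$.

  The values $\chi(\alpha)$ of the characters form an infinite, hence
  dense, subgroup of $\T$. Let $\chi(\alpha)\to1/q$ with
  $\chi(\alpha)\ne1/q$. For a fixed character $\chi_0$ and a fixed
  integer $k\neq0$, the character $\chi_0+k\chi$ is eventually
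  nontrivial. So the law of $(\theta,\chi(\theta))$ tends weakly to
  $m\times\lambda$. Fix $\chi$ with $\chi(\alpha)$ within
  $K'^{-3}/(2q')$ of $1/q$, so far along that the statements above hold
  for $(\theta,\chi(\theta))$ with errors below $K'^{-10}$. Define $\jj_n$
  and $\cc_n$ by substituting $z=\chi(\theta)$. Form $\Omega_{n+1}$ by
  adjoining $\chi$ and the next character in a fixed enumeration.

  On each $(n+1)$-cell contained in $c\in\mathcal C$, choose the value
  of $\Theta_{n+1}$ independently, with law $m$ conditioned on
  $\cc_n=c$. Apply \eqref{eq:sample} for $n+1$ with $\gamma=K'^{-7}$,
  and Markov's inequality. We find a choice for which $\Theta_{n+1}$ is
  $(n+1)$-uniform, the quantity in (1) has mean at most $CK^{-6}$, and
  $\Theta_{n+1}(y)$ is stable outside a set of measure $C/K'$. Both
  assertions follow.
\end{proof}

\subsection{Construction of the Conjugating Maps}

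\subsubsection{Words in commutators}

For $\varphi,\psi\in C_c^\infty(\R)$ of zero integral put
\[
  a_\varphi(s,y)=(s+\varphi(y),y),\qquad b_\psi(s,y)=(s,y+\psi(s)).
\]
A \emph{letter} is a map $[a_\varphi,b_\psi]^{\pm1}$, where
$[a,b]=aba^{-1}b^{-1}$. Its \emph{type} consists of the sign and of
$\psi$ up to translation. We use the following elementary fact: if all
points moved by both $a$ and $b$ lie in $Z$, then
\begin{equation}\label{eq:support}
  [a,b]\text{ is the identity outside }Z\cup aZ\cup bZ .
\end{equation}

\begin{lem}\label{lem:words}
  There are permutations $\sigma'_i$ satisfying \textup{(C)} at stage
  $n+1$, and words $\mathbf w_1,\mathbf w_2$ of length at most $N/300$
  in letters supported in the interior of $W_{n+1}$, such that
  $\mathbf w_1$ is an amplifier of stage $n+1$ and
  \[
    \mathbf w_2(s,y)=(s,\sigma'_{\lfloor2^{K'}s\rfloor}y)
    \quad\text{for most }(s,y)\in V_{n+1}.
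  \]
  The letters and their inverses have at most $22$ types. The functions
  $\varphi$ and $\psi$ are supported in $[0,1]$ and $[-1,2]$
  respectively, are bounded by $1$, and have $C^r$ norms at most
  $N^{C_r}$.
\end{lem}

\begin{proof}
  \emph{The amplifier.} Fix a smooth odd function $f$, positive on
  $(0,\infty)$, constant near infinity, with $f(x)=x/2$ on $[-1,1]$.
  Orbits of $(x,z)\mapsto(x+z+f(x),\,z+f(x))$ grow at most
  quadratically and satisfy
  \[
    x_{k+1}-2x_k+x_{k-1}=f(x_k).
  \]
  By the maximum principle, an orbit segment which begins and ends in
  $\{|x|\le1\}$ stays there. On this set the map is linear, with
  eigenvalues $2$ and $\frac12$. Conjugate it by a linear map to
  diagonal form, and rescale so that $B_{n+1}$ lies in the linear
  region. We obtain a map $\mathbf s$ of the plane, a product of at most
  ten horizontal and vertical shears, equal to $\diag(2,\frac12)$ on
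  $B_{n+1}$. The map $\mathbf s^{\log_2\Lambda'}$ acts on $B_{n+1}$ as
  required of an amplifier. The orbits involved, including their
  intermediate points between shears, stay in the square of half-side
  $d=CK'^2\eta'=C/K'$ about $o_{n+1}$.

  On this square each shear is a letter. Indeed, in centered
  coordinates let $\psi=4d$ on $[-d,d]$, and let $\varphi$ equal the
  profile of a horizontal shear on $[-d,d]$ and vanish on $[-5d,-3d]$.
  Then $[a_\varphi,b_\psi]=a_\varphi$ on the square. We may extend both
  functions with zero integral and with size and support $O(d)$. For
  vertical shears exchange the roles of $\varphi$ and $\psi$. Let
  $\hat{\mathbf s}$ be the product of these letters. It is supported
  within $\eps'/8$ of $o_{n+1}$, and we take
  $\mathbf w_1=\hat{\mathbf s}^{\log_2\Lambda'}$.

  \emph{Permutations of squares.} Use the dyadic grid whose side
  $\delta$ is half the length of an $(n+1)$-cell. Let $a$ shift row $0$
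  by one square and row $3$ by one square in the opposite direction. Let
  $b$ do the same to columns $0$ and $3$. Then $e=[a,b]$ is the product
  of the four $3$-cycles $(p,ap,bp)$, $p\in\{0,3\}^2$. Smoothing the
  profiles within $\delta N^{-3}$ of the edges of the rows and columns
  gives a letter that agrees with $e$ outside a set of area $N^{-2}$.

  Let $\tilde e$ be the translate of $e$ by $(5,-3)$. The only square
  moved by both is $(4,0)$. So $[e^{-1},\tilde e^{-1}]$ and
  $[e^{-1},\tilde e]$ are $3$-cycles, on $\{(3,0),(4,0),(5,0)\}$ and on
  $\{(3,0),(4,0),(5,1)\}$ respectively. Their translates connect the
  squares of $[-\frac34\eps',1]\times I_{n+1}$, so they generate the
  alternating group of these squares. This group is transitive on
  ordered triples. Hence every $3$-cycle, and then every even
  permutation, is a word of length at most $\delta^{-C}$. By
  transposing two squares outside $V_{n+1}$ if necessary, we obtain
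  every permutation of the squares of $V_{n+1}$.

  \emph{The baker's map.} Let $\mathbf b:V_{n+1}\to V_{n+1}$ act on each
  rectangle $[0,1]\times(\text{cell})$ as the baker's map that doubles
  $s$. Take a $2\times2$ block of squares in $V_{n+1}$ and exchange it
  with the block whose lower left corner is $o_{n+1}$. Apply
  $\hat{\mathbf s}$, which turns it into a row of four squares, and
  exchange these with the squares of the original block. This takes each
  column of the block onto one of its rows by a translate of
  $\diag(2,\frac12)$, and fixes the rest of $V_{n+1}$. Doing so for
  every block and then permuting squares gives $\mathbf b$.

  \emph{Addition.} Since $m$ is invariant, $\Theta_{n+1}$ and any of its
  translates can be coupled at mean distance at most $2K'^{-6}$. By
  Birkhoff's theorem on doubly stochastic matrices, a permutation of
  cells does as well. So for $1\le k\le K'$ there is a permutation
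  $\sigma^{(k)}$ for which
  $|\Theta_{n+1}\circ\sigma^{(k)}-\Theta_{n+1}-2^{K'-k}q'\alpha|_{n+1}$
  has mean at most $2K'^{-6}$. For $i=\sum_k i_k2^{K'-k}$ with
  $i_k\in\{0,1\}$, put
  \[
    \sigma'_i=(\sigma^{(K')})^{i_{K'}}\cdots(\sigma^{(1)})^{i_1}.
  \]
  This gives (C). Let $\mathbf p_k$ apply $\sigma^{(k)}$ to $y$ when
  $s\ge\frac12$, and do nothing otherwise. The map $\mathbf b$ shifts
  the binary digits of $s$ and keeps the cell of $y$, while
  $\mathbf p_k$ changes only the cell. Therefore
  \[
    \mathbf b^{-K'}\,\mathbf b\mathbf p_{K'}\cdots\mathbf b\mathbf p_1(s,y)
    =(s,\sigma'_{\lfloor2^{K'}s\rfloor}y).
  \]
  The corresponding word has length at most
  $K'\delta^{-C}\le\exp(CnK^{1/4}+CK^{1/4})\le N/300$. Replacing the
  translates of $e$ by letters changes it on a set of area at most
  $1/N$.
\end{proof}

List the letters $L_1,L_2,\dots$ needed to apply $\mathbf w_1$ and then
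$\mathbf w_1^{-1}$ one hundred times, then $\mathbf w_2$, and finally
$\mathbf w_2^{-1}$. There are at most $N$ of them. Choose increasing
integers $i_k$ such that the numbers $2^{-K}i_k$ are at least $3N^{-2}$
apart. For the letters of the final word they should lie in
$[1-\eps/2,1-\eps/4]$, and for all others in $[\eps/4,\eps/2]$. Put
$t_k=j_{200}+qi_k$ and
\[
  g'_t=L_k\cdots L_1\quad(t_k\le t<t_{k+1}),
\]
with $g'_t=\id$ before the first $t_k$ and from the last one on. Then
(A) and (B) hold at stage $n+1$. Moreover
\begin{equation}\label{eq:target}
  G_{n+1}R_{\rho'}G_{n+1}^{-1}=LR_{\rho'},
\end{equation}
where $L$ is $\kappa'_{t_k}L_k\kappa_{t_k}'^{-1}$ on level $t_k$ and the
identity elsewhere. It remains to reach a conjugate of $LR_{\rho'}$ from
$T_n$ by a small perturbation.

\subsubsection{Amplification}

\begin{lem}\label{lem:amp}
  Let $g$ be an amplifier of stage $n$. Let $\varphi,\psi$ be tame
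  functions of zero integral, supported in $[-\eta/4,\eta/4]$ and
  bounded by $\eta/20$. There are tiny maps $\hat a,\hat b$ supported in
  $B_n$ such that $[\hat a,g^{-1}\hat bg]$ is the map
  $[a_\varphi,b_\psi]$ in the coordinates $(\Lambda u,v)$, extended by
  the identity.
\end{lem}

\begin{proof}
  Let $\vartheta$ be a bump function supported in $(-1,1)$ and equal to
  $1$ on $[-\frac12,\frac12]$. Let $\hat a$ and $\hat b$ be the time-one
  maps of the Hamiltonians
  \[
    \Lambda^{-1}\vartheta(u/\eta)\int_{-\infty}^v\varphi,\qquad
    -\Lambda^{-1}\vartheta(v/\eta)\int_{-\infty}^u\psi .
  \]
  Put $Z_c=\{|\Lambda u|,|v|\le c\eta\}$. By the definition of an
  amplifier, the supports of $\hat a$ and $g^{-1}\hat bg$ meet only in
  $Z_{0.25}$. On $Z_{0.45}$ these two maps and their inverses agree with
  $a_\varphi^{\pm1}$ and $b_\psi^{\pm1}$. By \eqref{eq:support} both
  commutators are supported in $Z_{0.3}$. Starting there, all four steps
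  stay in $Z_{0.4}$, so the commutators agree.
\end{proof}

\subsubsection{The map $h$}

Put $\bar w=q'w'$, so that $\frac12\le\bar w<1-1/q$. For $t=\ell+qi$ we
have
\begin{equation}\label{eq:chart}
  R_{-\ell\beta}\,\kappa'_t(s',y)
  =\kappa_\ell\bigl(2^{-K}(i+y/q+\bar ws'),\,y\bigr).
\end{equation}
Fix one function $\psi$ of each type, and let that of $L_k$ be its
translate by $e_k$. Put $\bar s_k=2^{-K}(i_k+\bar we_k)$. We construct a
tame diffeomorphism $h=\tau h_0$ commuting with $R_\rho$ such that:
\begin{enumerate}
\item[(a)] in each level, $h$ acts on the band
  $|s-\bar s_k|\le N^{-6}$, $3\eps'\le y\le1-3\eps'$ by
  \[
    (s,y)\mapsto o_n+\bigl(N^3(s-\bar s_k-2^{-K}y/q),\;
    N^{-3}(10k+y)\bigr)\in B_n;
  \]
\item[(b)] $h=R_{j(y)\rho'}$ at most points, with $j$ as in Lemma
  \ref{lem:labels};
\item[(c)] $h$ is the identity near the boundary of the annulus, or,
  on the torus, wherever $s\notin[-\eps,1+\eps]$.
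\end{enumerate}

The map $h_0$ is the same on every level and is built in two moves.
First work in the disjoint slabs $|s-\bar s_k|\le N^{-2}$,
$\eps'\le y\le1-\eps'$. Move the $k$th band by the affine isotopy
\[
  (s,y)\mapsto\Bigl(\bar s_k+\frac{s-\bar s_k-c2^{-K}y/q}{1-c+cN^{-3}},\;
  (1-c)y+c\bigl(\tfrac12+N^{-3}(10k+y)\bigr)\Bigr),\quad 0\le c\le1 .
\]
When the slab is rescaled to a unit square, the coefficients of the
generating affine field have integral $O(\log N)$. Cut off its
Hamiltonian within $\eps'$ of the boundary of this square. By
\eqref{eq:bounds} the time-one map is tame. Second, translate the
resulting set horizontally by $-\eps/2-\bar s_k$, cutting off inside the
tube $[-\eps,1+\eps]\times(\frac12+N^{-3}[10k-1,10k+2])$. These tubes
are disjoint, and the same rescaling shows that this move is tame. Thus
$h_0$ satisfies (a), and its support has relative measure $O(1/N)$.

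We need a tame $\tau$ that satisfies (b) and (c) and fixes the copies of
$B_n$ pointwise. On the annulus take a twist $(x,y)\mapsto(x+f(y),y)$.
Here $f$ equals the fractional part of $j(y)\rho'$ on most of each
$(n+1)$-cell, and vanishes outside $I_{n+1}$ and for
$|y-\frac12|\le\eta$.

On the torus, let $J$ be a tame function supported in $I_{n+1}$ and
equal to $j$ on most of each cell. The complement of the cut has
coordinates $s$ and $t=\ell+y\in\R/q\Z$, where $\ell$ is the level. Put
$\varsigma(s,t)=(s,t+J(s))$. Let $\varpi$ act on each level by a tame map
supported in $(0,1)^2$ and equal to $(s,y)\mapsto(y,1-s)$ at most points.
To obtain it, use as Hamiltonian the area enclosed by the level curves of
$(s-\frac12)^{2/\eps}+(y-\frac12)^{2/\eps}$. Its flow has period one and
is a quarter turn at time $\frac14$. Compose the Hamiltonian with a
function that is the identity on $[2\eps,1-2\eps]$ and locally constant
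outside $[\eps,1-\eps]$, and apply \eqref{eq:bounds}. Then
$\varpi^{-1}\varsigma\varpi=R_{j(y)\rho}$ at most points. Let $\tau_0$ be
the shear $(s,y)\mapsto(s+2^{-K}J(y)/q,y)$ on each level, with its
Hamiltonian cut off near the boundary of $[0,1]^2$. It equals
$R_{j(y)\beta}$ at most points. We take
$\tau=\varpi^{-1}\varsigma\varpi\tau_0$.

\subsubsection{Changing the angle}

The flow $\Phi^t=hR_th^{-1}$ commutes with $R_\rho$ and has a tame
generator. We conjugate away its effect on the support of $G_n$. Let
$W^+=[-2\eps,1+2\eps]\times[2\eps,1-2\eps]$. On each copy
$\kappa_jW^+$ the generator has a Hamiltonian. Cutting it off gives a
flow $\Psi^t$, commuting with $R_\rho$, whose generator is tame, vanishes
on the copies of $W_n$, and agrees with that of $\Phi^t$ outside the
copies of $W^+$.

For $0\le j\le q$ the map $U_j=\Psi^{j\beta}\Phi^{-j\beta}$ is tiny. It
is supported in a small neighborhood of the copies of $W^+$, disjoint
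from the gap. Let $U$ be $U_j$ on level $j$ for $0\le j<q$. Let $D$ be
$U_q^{-1}$ on level $0$ and the identity elsewhere. Since
$U_{j+1}\Phi^\beta U_j^{-1}=\Psi^\beta$, we get
\begin{equation}\label{eq:F0}
  F_0:=(Uh)R_{\rho'}(Uh)^{-1}=D\Psi^\beta R_\rho .
\end{equation}
Since $\Psi^t$ fixes $\kappa_\ell W_n$ pointwise, for $0\le\ell<q$ we
also have
\begin{equation}\label{eq:Uh}
  Uh(z)=hR_{-\ell\beta}(z)\quad\text{whenever }
  hR_{-\ell\beta}(z)\in\kappa_\ell W_n .
\end{equation}

\subsubsection{Inserting the letters}

By \eqref{eq:chart}, (a) and \eqref{eq:Uh}, the map $Uh\kappa'_{t_k}$
sends $W_{n+1}$ into the copy of $B_n$ on level $j_{200}$, according to
\[
  (\Lambda u,v)=\bigl(\bar wN^{-3}(s'-e_k),\;N^{-3}(10k+y)\bigr).
\]
In these coordinates all letters of one type involve the same vertical
shear. Their horizontal shears lie in rows further apart than twice its
amplitude. Their product is therefore a single
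$[a_\varphi,b_\psi]^{\pm1}$, where $\varphi$ is the sum of the rescaled
profiles. It satisfies the hypotheses of Lemma \ref{lem:amp}, because
$\eta$ is much larger than $N^{-2}$.

Hence $\bar L=(Uh)L(Uh)^{-1}$ is supported on level $j_{200}$, where it
is a product of at most $88$ factors $\hat a^{\pm1}$ and
$g^{-1}\hat b^{\pm1}g$. Here $g$ is the amplifier in (A). Assign these
factors, in their order of application, to some of the levels
$j_1<\dots<j_{200}$. Factors of the first kind go to levels with
$g_j=\id$, and those of the second kind to levels with $g_j=g$. Let $Q$
act by the assigned factor on each of these levels, and by the identity
elsewhere. Then $P=G_nQG_n^{-1}$ is tiny.

For $1\le j<q$ the map $F_0$ takes $\kappa_{j-1}W_n$ to $\kappa_jW_n$ by
$R_\rho$. On each level $j<j_{200}$ let $\bar U$ be the product of the
factors assigned to levels $0,\dots,j$, and let $\bar U$ be the identity
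elsewhere. Then $QF_0=\bar U\bar LF_0\bar U^{-1}$. The map $G_n$
commutes with $\Psi^\beta$, and with $D$ because $g_0=\id$. With
\eqref{eq:target} and \eqref{eq:F0} this gives
\begin{equation}\label{eq:F}
  \begin{split}
    F&:=PD\Psi^\beta\,G_nR_\rho G_n^{-1}=G_nQF_0G_n^{-1}\\
     &\phantom{:}=(G_n\bar UUh)\,G_{n+1}R_{\rho'}G_{n+1}^{-1}\,
     (G_n\bar UUh)^{-1}.
  \end{split}
\end{equation}
On the torus, $G_n\bar UUh=\id$ and $F=R_{\rho'}$ on the gap. There we
need one more conjugacy, which is constructed in Section \ref{sec:slow}.

\begin{lem}\label{lem:slow}
  On the torus there is a diffeomorphism $O$, supported in the gap of
  stage $n$, with $\|O\|_r\le q'^{C_r}$, such that \textup{(D)} holds at
  stage $n+1$ with $E_nO$ in place of $E_{n+1}$. The set
  $\iota_{n+1}\Pi_{n+1}$ lies in the gap of stage $n$. We have
  $\nu_{n+1}\le12K^5/q'$, and $A_{n+1}=A_nS$ for an affine map $S$ within
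  $2^{-K/2}$ of the identity. For each $r$, the $C^r$ distances from
  $E_n[O,R_{\rho'}]E_n^{-1}$ to the identity are summable in $n$.
\end{lem}

On the annulus put $O=\id$. In both cases define
\[
  E_{n+1}=E_n\,O\,G_n\bar UUh .
\]
Then (D) holds, and stage $n+1$ is complete. Since $F=R_{\rho'}$ on the
support of $O$, equation \eqref{eq:F} gives
\begin{equation}\label{eq:step}
  T_{n+1}=E_nOFO^{-1}E_n^{-1}
  =\bigl(E_n[O,R_{\rho'}]E_n^{-1}\bigr)
   \bigl(E_nPD\Psi^\beta E_n^{-1}\bigr)\,T_n .
\end{equation}

Finally we locate the new levels in the old ones. The maps $O$ and $G_n$
have disjoint supports, so $H_n^{-1}E_{n+1}=O\bar UUh$. We claim that for
most $(t,s',y)$ with $(s',y)\in V_{n+1}$,
\begin{equation}\label{eq:position}
  H_n^{-1}E_{n+1}\kappa'_t(s',y)=\kappa_\ell(s,y),\qquad
  \ell+q\lfloor2^Ks\rfloor=t+j(y),
\end{equation}
with $0\le\ell<q$ and $(s,y)\in V_n$. Write $t+j(y)=\ell+qi$. Usually
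$i<2^K$, $y\in I_n$ and $\ell>j_{200}$. By \eqref{eq:chart} and
$\bar w+1/q<1$, the point
\[
  R_{j(y)\rho'}R_{-\ell\beta}\kappa'_t(s',y)
  =R_{-\ell\beta}\kappa'_{t+j(y)}(s',y)
\]
has the form required in \eqref{eq:position}. This correspondence is
injective and preserves area. So, by (b), we may replace $R_{j(y)\rho'}$
by $h$ for most points. Now apply \eqref{eq:Uh}, noting that $\bar U$ and
$O$ fix the resulting point.

\subsection{Completing the Construction}

\subsubsection{Convergence}

By \eqref{eq:bounds} and Lemma \ref{lem:words}, for $n\ge1$ we have
\[
  \log\|G_n\|_r\le C_rN_{n-1}^2\le C_r\exp(C\log^2K_n).
\]
A bound of the same form holds for $\bar U$, $U$, $h$ and $O$. Hence
\[
  \log\|E_{n+1}\|_r\le C_r\bigl(\log\|E_n\|_r+K_{n+1}^{1/20}\bigr),
\]
and so $\log\|E_n\|_r=O(K_n^{1/10})$ for each fixed $r$. Since
$PD\Psi^\beta$ is tiny, the middle factor in \eqref{eq:step} is within
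$2^{-K_n/2}$ of the identity in $C^r$ for large $n$. The first factor is
controlled by Lemma \ref{lem:slow}. Thus $T_n$ and $T_n^{-1}$ converge in
every $C^r$, and the limit $T$ is an area preserving diffeomorphism.

On the annulus $T_n=R_{\rho_n}$ near the boundary. So $T$ agrees there to
infinite order with the limiting rotation. On the torus the affine maps
$A_n$ converge to some $A$, with $\|A-A_n\|=o(\zeta_n)$. For large $n$,
near the segment $A([-\frac18,\frac18]\times\{0\})$, the map $T_n$ is the
translation by $DA_n(\nu_n\partial_\xi)$, and this vector tends to zero.
So $T$ agrees with the identity to infinite order along the segment.

\subsubsection{The isomorphism}

By (B), (C), Markov's inequality and \eqref{eq:position}, most points $z$
satisfy
\[
  E_{n+1}^{-1}z=\kappa'_t(s',y),\qquad
  H_n^{-1}z=\kappa_\ell(s,y),\qquad
  E_n^{-1}z=\kappa_\ell(s,\sigma_iy),
\]
where $i=\lfloor2^Ks\rfloor$, $\ell+qi=t+j(y)$, the conclusions of Lemma
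\ref{lem:labels} hold for $y$, and
\begin{equation}\label{eq:close}
  |\pi_{n+1}(z)-t\alpha-\Theta_{n+1}(y)|_{n+1}\le K'^{-4}.
\end{equation}
Here $t$ is also the level of $H_{n+1}^{-1}z$. As $\sum\eps_n<\infty$,
almost every $z$ has these properties for all large $n$.

By \eqref{eq:pi} we have $\pi_n(z)=\Theta_n(y)+(t+j(y))\alpha$. So Lemma
\ref{lem:labels}(1) and \eqref{eq:close} give
$|\pi_{n+1}(z)-\pi_n(z)|_n\le2K_n^{-4}$. Hence $\pi_n$ converges almost
everywhere to a map $\pi$, and
\begin{equation}\label{eq:limit}
  |\pi(z)-t\alpha-\Theta_{n+1}(y)|_{n+1}\le4K'^{-4}\le K'^{-3}/2 .
\end{equation}
The maps $T_n$ preserve area and converge uniformly. Therefore
$\pi_nT_n\to\pi T$ in measure, and $\pi T=\pi+\alpha$. The measure
$\pi_*\lambda$ is invariant under the translation, so it is $m$.

It remains to recover $z$ from $\pi(z)$. By \eqref{eq:limit} and Lemma
\ref{lem:labels}(2),
\[
  \ell=\jj_n(\pi(z)),\qquad j(y)=\jj_n(\pi(z)-t\alpha),\qquad
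  y\in\cc_n(\pi(z)-t\alpha).
\]
The first identity at the next step reads $t=\jj_{n+1}(\pi(z))$. So
$\pi(z)$ determines $t$, $\ell$ and $i$, and determines $y$ to within
$1/K'$. It thus determines $E_n^{-1}z$ to within $C/K'$, and $z$ to
within $C\|E_n\|_1/K_{n+1}$. This tends to zero, because
$\log\|E_n\|_1=O(K_n^{1/10})$ while $\log_2K_{n+1}\ge K_n^{1/4}$. Hence
$\pi$ is injective on a set of full measure and is an isomorphism. Apart
from Lemma \ref{lem:slow}, this proves Theorem \ref{thm:model}.

\section{Slowing Down Near a Segment}\label{sec:slow}

We prove Lemma \ref{lem:slow}. We modify the constant field
$\mathbf v=(\rho',1)$ inside $\iota_n\Pi_n$, in such a way that the
delays along each closed orbit add up to exactly zero.

Put $\omega=1/q'$. The orbits of $\mathbf v$ have period $q'$ and are the
level sets of $x-\rho'y\bmod\omega$. Along them $x-\rho y\bmod1/q$
increases at the rate $\beta$, so each of them crosses the gap once per
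period. Fix as a cross-section an orbit of $(\rho,1)$ outside the gap.

We have $\mathbf v=(\rho,1)+(\beta,0)$, $\|D\iota_n^{-1}\|\le q^2$ and
$\nu_n\ge1/q$. So there is a shear
$S(\xi,\zeta)=(\xi,\zeta+\gamma_0+\gamma_1\xi)$, with
$|\gamma_0|+|\gamma_1|\le2^{-K/2}$, such that $\iota_nS$ sends a field
$\nu\partial_\xi$ to $\mathbf v$ and the axis into the cut of stage
$n+1$. Here $\nu_n/2\le\nu\le2\nu_n$. Use $\iota_nS$ as coordinates on
$\Pi=[-\xi_n,\xi_n]\times[-\zeta_n/2,\zeta_n/2]$, where $\mathbf v$ has
the Hamiltonian $c=\nu\zeta$.

Between two visits to the cross-section, an orbit crosses $\Pi$ once at
each value of $c$ in one residue class modulo $\omega$. Lifting to the
plane, we see that the times of these crossings depend affinely on $c$.
So they occur in monotone order. We assume the order is increasing; the
other case is symmetric.

\subsection*{The new field}

We halve the speed repeatedly on nested rectangles. Put
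\[
  z_k=(1-4K^{-2})^k\zeta_n/2,\qquad \nu^{(k)}=2^{-k}\nu,\qquad
  c_k=\nu^{(k)}z_k .
\]
Let $k_*$ be the largest $k$ with $c_k\ge K^4\omega$. By (D) we have
$1\le k_*\le K$. Hence $z_k\ge\zeta_n/4$ for $k\le k_*$, and
$c_{k_*}<3K^4\omega$.

Choose an odd function $Y$ with $Y'\ge K^{-2}$ and derivatives of order
$r$ bounded by $K^{C_r}$, such that
\[
  Y(u)=2u\ \text{ for }|u|\le\tfrac12-K^{-2},\qquad
  Y(u)=u\ \text{ for }|u|\ge1-K^{-2}.
\]
Put $d_k(c)=z_k\bigl(Y(c/c_k)-c/c_k\bigr)$, and let $\bar d_k(c)$ be the
average of $d_k$ over $[c-\omega/2,c+\omega/2]$. For $k<k_*$ the function
$\bar d_k$ is supported in $|c|<c_k$, equals $c/\nu^{(k)}$ for
$|c|\le c_{k+1}$, and satisfies
\[
  1/\nu^{(k)}+\bar d_k'\ge K^{-2}/\nu^{(k)} .
\]
Let $0\le\vartheta_k\le1$ be a bump function supported in
$|\xi|<\xi_n-(k+1)K^{-3}$ and equal to $1$ for
$|\xi|\le\xi_n-(k+2)K^{-3}$, with derivatives of order $r$ bounded by
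$K^{C_r}$. Define a new Hamiltonian $c=\tilde c(\xi,\zeta)$ by
\begin{equation}\label{eq:stream}
  \zeta=\frac c\nu+\sum_{k<k_*}\vartheta_k(\xi)\bar d_k(c).
\end{equation}
Where $k$ is the last index that contributes, the right side equals
$c/\nu^{(k)}+\vartheta_k\bar d_k$. Its derivative in $c$ is then at least
$K^{-2}/\nu^{(k)}$. So $\tilde c$ is well defined, and rescaling $c$ by
$c_k$ shows that $\|\tilde c\|_r\le\nu K^{C_r}$. Its Hamiltonian field
$\tilde{\mathbf v}$ agrees with $\mathbf v$ near $\partial\Pi$, and we
extend it by $\mathbf v$.

Put $\nu_{n+1}=\nu^{(k_*)}$ and $\zeta_{n+1}=K^{-7}$. Then
$\tilde{\mathbf v}=\nu_{n+1}\partial_\xi$ on $\Pi_{n+1}$, and
\[
  \omega\le\nu_{n+1}\le12K^5\omega,\qquad
  \nu_{n+1}\zeta_{n+1}\le\eps'\omega .
\]

\subsection*{The conjugacy}

Along $\tilde{\mathbf v}$ the time element is $\partial_c\zeta\,d\xi$.
Put $l_k=\int\vartheta_k$. By \eqref{eq:stream}, a crossing of $\Pi$ at
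the value $c$ is delayed by
\[
  \sum_kl_k\bar d_k'(c)=\frac1\omega\sum_kl_k
  \bigl(d_k(c+\omega/2)-d_k(c-\omega/2)\bigr).
\]
Summed over a residue class, these delays telescope. The delay
accumulated before the crossing at $c$ is
\[
  \Delta(c)=\frac1\omega\sum_kl_k\,d_k(c-\omega/2),
\]
and the total delay is zero. Thus every orbit of $\tilde{\mathbf v}$ has
period $q'$.

Let $O$ take the point reached from the cross-section in time $t$ along
$\mathbf v$ to the point reached in time $t$ along $\tilde{\mathbf v}$.
This is an area preserving diffeomorphism with
$O_*\mathbf v=\tilde{\mathbf v}$. On each orbit it is the identity before
the first crossing of $\Pi$ and after the last. So it is supported in the
gap.

Away from $\Pi$, the map $O^{-1}$ moves points along $\mathbf v$ by the
accumulated delay. On $\Pi$ it sends $(\xi,\zeta)$ to the point reached
along $\mathbf v$ from the point $(-\xi_n,c/\nu)$ of $\Pi$ in the time
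\begin{equation}\label{eq:time}
  \Delta(c)+\frac{\xi+\xi_n}\nu
  +\sum_k\bar d_k'(c)\int_{-\xi_n}^\xi\vartheta_k,
  \qquad c=\tilde c(\xi,\zeta).
\end{equation}
These formulas give $\|O\|_r\le q'^{C_r}$.

On $\Pi_{n+1}$ we have $c=\nu_{n+1}\zeta$ and $|c|\le\omega$. There every
$d_k$ is linear at the arguments that occur, and every $\vartheta_k$
equals $1$. So \eqref{eq:time} is affine in $(\xi,\zeta)$, with slopes at
most $Cq'$. Hence
\[
  \iota_{n+1}=O^{-1}\iota_nS|_{\Pi_{n+1}}
\]
is affine, with $\|D\iota_{n+1}\|\le Cq'\le q'^2$. Its image lies in the
gap of stage $n$. It sends $\nu_{n+1}\partial_\xi$ to $\mathbf v$ and the
axis into the new cut, and $E_nO\iota_{n+1}=A_nS$. This proves (D).

\subsection*{The size of the perturbation}

The map $[O,R_{\rho'}]$ is the time-one map of $\tilde{\mathbf v}$
composed with the inverse of that of $\mathbf v$. The two fields differ
only inside $\Pi$, at distance at least $K^{-3}$ from $\partial\Pi_n$.
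In the coordinates $(\xi,\zeta)$ both have $C^r$ norm at most
$\nu_nK_n^{C_r}$ on $\Pi_n$. For large $n$,
\[
  \nu_n\le12K_{n-1}^5/q_n\le2^{-K_{n-1}/2},\qquad
  K_n\le2^{K_{n-1}^{1/4}+1},
\]
so $\nu_nK_n^{C_r}$ is summable and eventually much smaller than
$K_n^{-3}$. The commutator is then supported in $\iota_n\Pi_n$. There
$E_n\iota_n=A_n$, and the affine maps $A_n$ converge. Hence
$E_n[O,R_{\rho'}]E_n^{-1}$ is within $O(\nu_nK_n^{C_r})$ of the identity
in $C^r$. This proves Lemma \ref{lem:slow}, and with it Theorems
\ref{thm:main} and \ref{thm:model}.

\begin{thebibliography}{99}

\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth
    ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc.
  \textbf{23} (1970), 1--35.

\bibitem{Ba} S. Banerjee, \emph{Non-standard real-analytic realizations
    of some rotations of the circle}, arXiv:1501.01531.

\bibitem{BK} S. Banerjee and P. Kunde, \emph{Real-analytic AbC
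    constructions on the torus}, arXiv:1611.06621.

\bibitem{Be} M. Benhenda, \emph{Smooth pseudo-rotations
    measure-theoretically isomorphic to circle rotations of rationally
    independent angle}, arXiv:2604.11210.

\bibitem{BGH} P. Berger, N. Gourmelon and M. Helfter, \emph{Every
    diffeomorphism is a total renormalization of a close to identity
    map}, arXiv:2210.09064.

\bibitem{BMPR} M. Bruveris, P. W. Michor, A. Parusi\'nski and A. Rainer,
  \emph{Moser's theorem on manifolds with corners}, Proc. Amer. Math.
  Soc. \textbf{146} (2018), 4889--4897.

\bibitem{FK} B. Fayad and A. Katok, \emph{Constructions in elliptic
    dynamics}, Ergodic Theory Dynam. Systems \textbf{24} (2004),
  1477--1520.

\bibitem{FSW} B. Fayad, M. Saprykina and A. Windsor, \emph{Nonstandard
    smooth realizations of Liouville rotations}, arXiv:math/0608322.

\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, \emph{Homoclinic
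    tangencies of arbitrarily high orders in conservative and
    dissipative two-dimensional maps}, Nonlinearity \textbf{20} (2007),
  241--275.

\bibitem{K79} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces},
  Ann. of Math. \textbf{110} (1979), 529--547.

\bibitem{K80} A. Katok, \emph{Lyapunov exponents, entropy and periodic
    orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980),
  137--173.

\bibitem{LT} P. Le Calvez and F. A. Tal, \emph{Topological horseshoes for
    surface homeomorphisms}, Duke Math. J. \textbf{171} (2022),
  2519--2626.

\bibitem{Moore} C. Moore, \emph{Generalized shifts: unpredictability and
    undecidability in dynamical systems}, Nonlinearity \textbf{4}
  (1991), 199--230.

\bibitem{OAI} OpenAI, \emph{A zero-entropy system without a smooth
    positive-volume model}, preprint (2026), github.com/openai/math.

\bibitem{WYZ} J. Wang, P. Yu and Q. Zhou, \emph{Smooth mixing
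    pseudo-rotations of the disc}, arXiv:2612.39671.

\end{thebibliography}

\end{document}
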